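\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\ex}{\mathrm{ex}}
\newcommand{\F}{\mathbb{F}}

\title{Tur\'an exponents of even cycles in the hypercube}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The hypercube $Q_n$ is the graph on the subsets of $\{1,\dots,n\}$ in which two sets are adjacent if they differ in one element. For $k\ge3$, we show that a subgraph of $Q_n$ with no cycle of length $4k+2$ has $O(n^{\frac12+\frac1{2\lceil k/2\rceil}}2^n)$ edges, and we prove a supersaturation result above this bound. It follows that the Tur\'an exponent of $C_{2\ell}$ in the hypercube is $\frac12+\Theta(1/\ell)$ for both parities of $\ell$. For odd $\ell$, the earlier bounds left a gap between $\frac12$ and $\frac23$. We also show that the maximum number of edges in a $C_8$-free subgraph of $Q_n$ is $\Theta(n^{3/4}2^n)$, so Chung's upper bound for this cycle is sharp.
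\end{abstract}

\section{Introduction}

Let $Q_n$ be the graph whose vertices are the subsets of $[n]$, two sets being adjacent if their symmetric difference has size one. It has $n2^{n-1}$ edges. For a graph $F$, we write $\ex(Q_n,F)$ for the largest number of edges in a subgraph of $Q_n$ containing no copy of $F$. The problem of estimating $\ex(Q_n,C_{2\ell})$ was raised by Erd\H{o}s~\cite{Erdos}.

A positive proportion of the edges of $Q_n$ can be kept while avoiding $C_4$. The same holds for $C_6$ (see~\cite{Chung,Conder}) and, by a result of Grebennikov and Marciano~\cite{GM}, for $C_{10}$. Every other even cycle has $\ex(Q_n,C_{2\ell})=o(n2^n)$, and for these cycles the question is which power of $n$ multiplies $2^n$. We call
\[
\gamma(\ell):=\limsup_{n\to\infty}\frac{\log\big(\ex(Q_n,C_{2\ell})/2^n\big)}{\log n}
\]
the \emph{Tur\'an exponent} of $C_{2\ell}$ in the hypercube.

A lower bound comes from random subgraphs, see~\cite{Conlon}. A copy of $C_{2\ell}$ changes each coordinate an even number of times, so $Q_n$ has $O(n^\ell2^n)$ copies. Keep each edge with probability $cn^{-(\ell-1)/(2\ell-1)}$ for a small constant $c$, and delete one edge from each surviving copy. This gives
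\begin{equation}\label{eq:random}
\ex(Q_n,C_{2\ell})=\Omega\big(n^{\frac12+\frac1{4\ell-2}}2^n\big).
\end{equation}
For even $\ell$, Chung proved an upper bound of the same shape.

\begin{theorem}[\cite{Chung}]\label{thm:chung}
For every $k\ge2$, we have $\ex(Q_n,C_{4k})=O\big(n^{\frac12+\frac1{2k}}2^n\big)$.
\end{theorem}

Odd $\ell$ has proved harder. F\"uredi and \"Ozkahya~\cite{FO1,FO2} showed that $\gamma(\ell)<1$ for all odd $\ell\ge7$, and in particular that $\gamma(7)\le\frac67$. Conlon~\cite{Conlon} gave a different proof through Tur\'an numbers of hypergraphs. Along this route, Axenovich~\cite{Axenovich} obtained $\gamma(\ell)\le\frac56+O(1/\ell)$, and Tomon~\cite{Tomon} obtained $\gamma(\ell)\le\frac23+O(\log\ell/\ell)$. To our knowledge these are the best bounds available, and the order of $\ex(Q_n,C_{2\ell})$ has not been determined for any $\ell\notin\{2,3,5\}$. This leaves two basic questions.

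\begin{question}\label{q:main}
Is Theorem~\ref{thm:chung} sharp for some $k$? Does $\gamma(\ell)$ tend to $\frac12$ along odd $\ell$?
\end{question}

In this paper, we answer both questions positively. For the first, we have the following.

\begin{theorem}\label{thm:C8}
As $n\to\infty$,
\[
\Big(\frac14-o(1)\Big)n^{3/4}2^n\le\ex(Q_n,C_8)\le\Big(\frac12+o(1)\Big)n^{3/4}2^n .
\]
Moreover, the edges of $Q_n$ can be colored with $(2+o(1))n^{1/4}$ colors so that no copy of $C_8$ is monochromatic.
\end{theorem}

The upper bound here is Chung's. The new part is the lower bound, where \eqref{eq:random} gives only $\Omega(n^{4/7}2^n)$.

Our main result concerns the second question. We state it as a supersaturation theorem.

\begin{theorem}\label{thm:main}
For every $k\ge3$, there are constants $C,c>0$ such that the following holds. If $G\subseteq Q_n$ has average degree $d\ge Cn^{\frac12+\frac1{2\lceil k/2\rceil}}$, then $G$ contains at least
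\[
c\,n^{2k+1}2^n\Big(\frac dn\Big)^{4k+3}
\]
copies of $C_{4k+2}$. In particular,
\[
\ex(Q_n,C_{4k+2})=O\big(n^{\frac12+\frac1{2\lceil k/2\rceil}}2^n\big).
\]
\end{theorem}

For example, $\gamma(7)\le\frac34$ and $\gamma(11)\le\frac23$. The number of copies is within a factor $O(n/d)$ of the expected number in a random subgraph of the same density. Combining Theorem~\ref{thm:main} with \eqref{eq:random} and Theorem~\ref{thm:chung} settles the second part of Question~\ref{q:main}, with the correct rate of convergence.

\begin{corollary}\label{cor:limit}
For every $\ell\ge6$,
\[
\frac12+\frac1{4\ell-2}\le\gamma(\ell)\le\frac12+\frac2{\ell-1}.
\]
\end{corollary}

The proof of Theorem~\ref{thm:main} follows the plan used by Deng, Han, Nie and Spiro~\cite{DHNS} to count odd linear cycles in hypergraphs. They apply supersaturation for even cycles in an auxiliary graph, change the parity inside a single hyperedge, and extend greedily after discarding the pairs with few extensions. In the hypercube, the role of the hyperedge is played by a vertex together with three of its neighbors.

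The same method applies to all long subdivisions. The paths may have different lengths, and the only parity restriction is the necessary one that the graph be bipartite.

\begin{theorem}\label{thm:sub}
Let $a\ge2$. Let $F$ be a bipartite graph obtained from some graph by replacing its edges with internally disjoint paths, each of length at least $16a$. Then $\ex(Q_n,F)=O\big(n^{\frac12+\frac1{2a}}2^n\big)$.
\end{theorem}

Finally, Tomon~\cite{Tomon} proved that a large $n$-vertex $3$-uniform hypergraph with $n^{2+\alpha}$ edges contains a triangulation of the M\"obius strip on $O(\frac1\alpha\log\frac1\alpha)$ vertices, and that $\frac1\alpha$ vertices may be needed. Our key lemma closes this gap up to a constant factor.

\begin{proposition}\label{prop:mobius}
For every $a\ge2$, there is a constant $C$ such that every $n$-vertex $3$-uniform hypergraph with at least $Cn^{2+1/a}$ edges contains a triangulation of the M\"obius strip on $6a-3$ vertices.
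\end{proposition}

\subsection{Notation}

For $x\subseteq[n]$ and $i\in[n]$, we write $x+i$ for $x\triangle\{i\}$. The edge between $x$ and $x+i$ has \emph{direction} $i$. Subgraphs of $Q_n$ are spanning, so a subgraph of average degree $d$ has $d2^{n-1}$ edges. The length of a path is its number of edges, and its \emph{interior} is the set of its vertices other than the two ends.

A \emph{cherry} $uyv$ is a path of length two with \emph{center} $y$; we identify it with $vyu$. For $G\subseteq Q_n$ and $x\subseteq[n]$, the \emph{link} $\Gamma_x$ is the graph on $[n]$ in which $ij$ is an edge if $x+i+j$ is adjacent in $G$ to both $x+i$ and $x+j$. The cherry of $G$ with center $y$ and ends $y+i$, $y+j$ corresponds to the edge $ij$ of $\Gamma_{y+i+j}$. This is a bijection between the cherries of $G$ and the edges of all links. Hence, if $G$ has average degree $d$, convexity gives
\begin{equation}\label{eq:cherries}
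\sum_xe(\Gamma_x)=\sum_y\binom{d_G(y)}2\ge2^n\binom d2 .
\end{equation}
A path or cycle $i_0i_1i_2\cdots$ in $\Gamma_x$ \emph{lifts} to the path or cycle
\[
x+i_0,\quad x+i_0+i_1,\quad x+i_1,\quad x+i_1+i_2,\quad x+i_2,\ \dots
\]
in $G$, which is twice as long.

\subsection{Related work}

Links and the count \eqref{eq:cherries} come from Chung's proof of Theorem~\ref{thm:chung}. The idea of forming $C_{4k+2}$ from two cycles of length divisible by four that share an edge is due to F\"uredi and \"Ozkahya~\cite{FO1,FO2}. We show that the two cycles can be made otherwise disjoint with no loss in the exponent. K\"uhn and Osthus~\cite{KO} used a related gluing of short cycles into long ones in general graphs. Our flexible edges are a bounded-length, counting relative of the admissible edges of Kupavskii, Polyanskii, Tomon and Zakharov~\cite{KPTZ}, who built surfaces from cycles in vertex links; see also Sankar~\cite{Sankar}.

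The coloring in Theorem~\ref{thm:C8} combines the additive colorings of Chung~\cite{Chung} and Conder~\cite{Conder} with the classical algebraic construction of $C_4$-free graphs~\cite{ERS}. Axenovich, Martin and Winter~\cite{AMW} proved that $\ex(Q_n,F)=o(n2^n)$ for certain subdivisions $F$ of complete and complete bipartite graphs.

\section{Proof}

We first give the construction for $C_8$. We then show that all but a few cherries can be replaced by long paths avoiding any prescribed small set, and we derive the remaining results from this.

\subsection{Proof of Theorem~\ref{thm:C8}}

For the upper bound, let $G\subseteq Q_n$ be $C_8$-free with average degree $d$. Every link is $C_4$-free, and so it has at most $(\frac12+o(1))n^{3/2}$ edges~\cite{ERS}. By \eqref{eq:cherries}, we have $d\le(1+o(1))n^{3/4}$, as required.

The lower bound follows from the coloring statement by taking the largest color class. A \emph{layer} of $Q_n$ consists of the edges between the sets of size $m$ and those of size $m+1$, for some $m$. The sets of size $m$ are its \emph{lower} vertices. For $j\notin S$, we write $(S,j)$ for the edge between $S$ and $S+j$. We begin by listing the $8$-cycles in a layer.

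\begin{lemma}\label{lem:types}
For every $8$-cycle contained in a layer, there are a set $X$ and distinct $i,i',j,j'\notin X$ such that its lower vertices are, in cyclic order, either
\begin{itemize}
\item[(I)] $X+i,\quad X+j,\quad X+i',\quad X+j'$, \quad or
\item[(II)] $X+i+j,\quad X+i'+j,\quad X+i'+j',\quad X+i+j'$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $S_1,S_2,S_3,S_4$ be the lower vertices in cyclic order. Consecutive ones are at distance two in $Q_n$. The other four vertices of the cycle are the unions $S_t\cup S_{t+1}$, which must be distinct.

Suppose two opposite lower vertices, say $S_1$ and $S_3$, are at distance four, and put $X=S_1\cap S_3$. Each of $S_2,S_4$ consists of $X$, one element of $S_1\setminus X$ and one element of $S_3\setminus X$. If they use the same element of $S_1\setminus X$, then $S_2\cup S_3=S_3\cup S_4$. If they use the same element of $S_3\setminus X$, then $S_1\cup S_2=S_4\cup S_1$. Both are impossible, so we have (II).

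Otherwise, any two of the $S_t$ are at distance two. A lower vertex at distance two from both $S_1$ and $S_2$ either contains $X=S_1\cap S_2$ or is contained in $S_1\cup S_2$. The second option for $S_3$ gives $S_2\cup S_3=S_1\cup S_2$, and for $S_4$ it gives $S_4\cup S_1=S_1\cup S_2$. So all four sets contain $X$, and we have (I).
\end{proof}

\begin{proof}[Proof of the coloring statement]
Let $q$ be the least odd prime with $q^4\ge n$, so that $q=(1+o(1))n^{1/4}$. Fix a non-square $\eta\in\F_q$, and define a bilinear form on $\F_q^2$ by
\[
\beta(u,w)=(u_1w_1-\eta u_2w_2)+(u_1w_2-u_2w_1).
\]
It has the property that
\begin{equation}\label{eq:beta}
\beta(u,w)=\beta(w,u)=0\quad\Longrightarrow\quad u=0\ \text{ or }\ w=0 .
\end{equation}
Indeed, the first bracket is symmetric and the second is antisymmetric, so both vanish. If $u\ne0$, the second bracket gives $w=\lambda u$ for some $\lambda$. The first then gives $\lambda(u_1^2-\eta u_2^2)=0$, and hence $\lambda=0$.

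Assign distinct labels $(\mu_j,\nu_j,\xi_j)\in\F_q^2\times\F_q\times\F_q$ to the elements $j\in[n]$, and put
\[
B(g,j)=\beta(\mu_g,\mu_j)+\nu_g,\qquad h(S,j)=\xi_j+\sum_{g\in S}B(g,j).
\]
Give the edge $(S,j)$ the color $\big(|S|\bmod2,\ h(S,j)\big)$. This uses at most $2q$ colors.

Suppose there is a monochromatic $8$-cycle. Two edges that share a vertex and have the same value of $|S|\bmod 2$ lie in the same layer. So the cycle lies in one layer, and Lemma~\ref{lem:types} applies. Note that both (I) and (II) describe the same cycle after swapping $i$ with $i'$, swapping $j$ with $j'$, or exchanging the pair $\{i,i'\}$ with the pair $\{j,j'\}$.

The two edges of direction $j$ are $(X+i,j)$ and $(X+i',j)$ in case (I). In case (II), they are $(X+i+j',j)$ and $(X+i'+j',j)$. They have the same color, so in both cases $B(i,j)=B(i',j)$. By symmetry,
\begin{equation}\label{eq:four}
\begin{aligned}
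B(i,j)&=B(i',j),\qquad& B(i,j')&=B(i',j'),\\
B(j,i)&=B(j',i),& B(j,i')&=B(j',i').
\end{aligned}
\end{equation}
Subtracting the two equations in each row gives
\[
\beta(\mu_i-\mu_{i'},\,\mu_j-\mu_{j'})=0=\beta(\mu_j-\mu_{j'},\,\mu_i-\mu_{i'}).
\]
By \eqref{eq:beta} and symmetry, we may assume that $\mu_i=\mu_{i'}$. The first equation of \eqref{eq:four} then gives $\nu_i=\nu_{i'}$. Thus replacing $i$ with $i'$ in either argument of $B$ does not change its value.

In case (I), the cycle contains $(X+j,i)$ and $(X+j,i')$. In case (II), it contains $(X+i'+j,i)$ and $(X+i+j,i')$. In each case, the values of $h$ on these two edges differ by $\xi_i-\xi_{i'}$. Hence $\xi_i=\xi_{i'}$, and so $i$ and $i'$ have the same label, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

As in~\cite{DHNS}, we use the supersaturation theorem of Simonovits for even cycles. A proof is given by Morris and Saxton~\cite[Theorem 1.5]{MS}.

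\begin{theorem}[\cite{MS}]\label{thm:sim}
For every $a\ge2$, there are $k_0,\delta>0$ such that every $n$-vertex graph with $e\ge k_0n^{1+1/a}$ edges contains at least $\delta(e/n)^{2a}$ copies of $C_{2a}$.
\end{theorem}

\begin{definition}
Let $a\ge2$ and $s\ge0$ be integers, and let $\kappa>0$. An edge $ij$ of a graph $\Gamma$ is \emph{$(a,s,\kappa)$-flexible} if, for every $Z\subseteq V(\Gamma)\setminus\{i,j\}$ with $|Z|\le s$, the graph $\Gamma-Z$ contains at least $\kappa$ paths of length $2a-1$ between $i$ and $j$. A cherry of $G\subseteq Q_n$ is $(a,s,\kappa)$-flexible if the corresponding edge is $(a,s,\kappa)$-flexible in its link.
\end{definition}

\begin{lemma}\label{lem:few}
For all $a\ge2$ and $s\ge0$, there is $K=K(a,s)\ge1$ such that, for every $\kappa>0$, every $n$-vertex graph $\Gamma$ has at most
\[
K\max\big\{n^{1+1/a},\ n(\kappa n)^{1/(2a-1)}\big\}
\]
edges that are not $(a,s,\kappa)$-flexible. For $\kappa=1$, this bound equals $Kn^{1+1/a}$.
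\end{lemma}

\begin{proof}
Let $\rho$ be the number of such edges. For each such edge $f$, fix a set $Z_f$ witnessing that it is not flexible. Choose $R\subseteq V(\Gamma)$ uniformly at random. Let $\Gamma'$ be the graph on $V(\Gamma)$ formed by the non-flexible edges $f$ with $f\subseteq R$ and $Z_f\cap R=\emptyset$. Since $Z_f$ is disjoint from $f$, each non-flexible edge is kept with probability at least $2^{-s-2}$. Fix $R$ for which $e:=e(\Gamma')\ge2^{-s-2}\rho$.

A $2a$-cycle of $\Gamma'$ through $f$ lies inside $R$, so it yields a path of length $2a-1$ in $\Gamma-Z_f$ between the ends of $f$. Therefore every edge of $\Gamma'$ is in fewer than $\kappa$ such cycles, and $\Gamma'$ has at most $\kappa e$ copies of $C_{2a}$. By Theorem~\ref{thm:sim}, either $e<k_0n^{1+1/a}$ or $\delta(e/n)^{2a}\le\kappa e$. The latter means that $e\le n(\kappa n/\delta)^{1/(2a-1)}$. The lemma follows, as $\rho\le2^{s+2}e$.
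\end{proof}

\begin{lemma}\label{lem:detour}
Let $uyv$ be an $(a,s,\kappa)$-flexible cherry of $G\subseteq Q_n$, and let $S$ be any set of at most $s$ vertices of $Q_n$. Then $G$ contains at least $\kappa$ paths of length $4a-2$ between $u$ and $v$ whose interiors avoid $S\cup\{y\}$.
\end{lemma}

\begin{proof}
Write $u=y+i$, $v=y+j$ and $x=y+i+j$, so that $u=x+j$ and $v=x+i$. For a vertex $w$, let $T(w)=(w\triangle x)\setminus\{i,j\}$. Form a set $Z$ by choosing one element of $T(w)$ for each $w\in S$ with $T(w)\ne\emptyset$. Then $|Z|\le s$ and $i,j\notin Z$. So $\Gamma_x-Z$ contains at least $\kappa$ paths $i_0i_1\cdots i_{2a-1}$ with $i_0=j$ and $i_{2a-1}=i$. They lift to distinct paths of length $4a-2$ from $u$ to $v$.

If $w$ is an interior vertex of such a lift, then $T(w)$ is a non-empty subset of $\{i_1,\dots,i_{2a-2}\}$, because $2a-1\ge3$. Since $T(y)=\emptyset$, we have $w\ne y$. Since $T(w)$ is non-empty and disjoint from $Z$, we have $w\notin S$.
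\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $a=\lceil k/2\rceil$, $b=k+1-a$ and $s=4k$, so that $2\le a\le b$. Let $K$ be the larger of $K(a,s)$ and $K(b,s)$, and take $C=4\sqrt K$. Then $d\ge4$ and $d^2\ge16Kn^{1+1/a}$. For $t\in\{a,b\}$, set
\[
\kappa_t=\frac1n\Big(\frac{d^2}{16Kn}\Big)^{2t-1}.
\]
Call a cherry \emph{flexible} if it is $(t,s,\kappa_t)$-flexible for both $t=a$ and $t=b$. By Lemma~\ref{lem:few}, for each of the two values of $t$, every link has at most $d^2/16$ edges that are not $(t,s,\kappa_t)$-flexible. So \eqref{eq:cherries} shows that the number of flexible cherries is at least
\[
2^n\Big(\binom d2-\frac{d^2}8\Big)\ge\frac{d^2}4\,2^n .
\]

For each of the $d2^n$ ordered pairs $(y,v)$ with $yv\in E(G)$, let $f(y,v)$ be the number of vertices $u$ for which $uyv$ is flexible. The average of $f$ is at least $d/2$. By convexity,
\[
\sum_{(y,v)}f(y,v)\big(f(y,v)-1\big)\ge d2^n\cdot\frac d2\Big(\frac d2-1\Big)\ge\frac{d^3}8\,2^n .
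\]
The left side counts the quadruples $(y,u,v,w)$ in which $u,v,w$ are distinct neighbors of $y$ and both $uyv$ and $vyw$ are flexible.

Fix such a quadruple. By Lemma~\ref{lem:detour}, there are at least $\kappa_a$ paths $P$ of length $4a-2$ from $u$ to $v$ that avoid $w$ and $y$. Each has $4a-1\le s$ vertices. So for each $P$, there are at least $\kappa_b$ paths $P'$ of length $4b-2$ from $v$ to $w$ whose interiors avoid $V(P)\cup\{y\}$. The paths $P$ and $P'$ and the cherry $wyu$ form a cycle of length
\[
(4a-2)+(4b-2)+2=4k+2 .
\]
A cycle arises in this way at most $2(4k+2)$ times, since the vertex $y$ and an orientation of the cycle determine all the choices. As $(2a-1)+(2b-1)=2k$, the number of copies of $C_{4k+2}$ is at least
\[
\frac{d^32^n\kappa_a\kappa_b}{16(4k+2)}=\frac{1}{16(4k+2)(16K)^{2k}}\cdot n^{2k+1}2^n\Big(\frac dn\Big)^{4k+3}. \qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sub}}

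We find two adjacent vertices whose neighborhoods are well connected by the paths of Lemma~\ref{lem:detour}. We then place the \emph{branch vertices} of $F$, that is, the vertices of the graph that was subdivided, in these two neighborhoods.

\begin{proof}[Proof of Theorem~\ref{thm:sub}]
We may assume that $F$ has an edge and that $n$ is large. Let $t$ be the number of vertices of $F$, and put $s=3t$. In this proof, a cherry of a subgraph of $Q_n$ is \emph{flexible} in that subgraph if it is $(b,s,1)$-flexible for every $b$ with $a\le b\le t$. Otherwise it is \emph{rigid}. By Lemma~\ref{lem:few}, there is a constant $K$ such that every subgraph of $Q_n$ has at most $Kn^{1+1/a}2^n$ rigid cherries. Define $D>0$ by $D^2=32Kn^{1+1/a}$. We show that every $G\subseteq Q_n$ with at least $3D2^n$ edges contains $F$.

While some vertex has positive degree less than $D$, delete its edges. At most $D2^n$ edges are lost. So we may assume that $e(G)\ge2D2^n$ and that every non-isolated vertex $x$ has degree $d(x)\ge D$.

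For such a vertex $x$, let $r(x)$ be the number of rigid cherries of $G$ with center $x$. A neighbor $u$ of $x$ is \emph{good for $x$} if at most $d(x)/4$ cherries $uxv$ are rigid in $G$. At most $8r(x)/d(x)$ neighbors are not good for $x$. Call $x$ \emph{tame} if at most $d(x)/4$ of its neighbors are not good for it. If $x$ is not tame, then $d(x)<32r(x)/d(x)$.

\begin{claim}\label{cl:join}
Let $x$ be tame, and let $u,u'$ be distinct neighbors that are good for $x$. Let $\lambda$ be even with $12a-6\le\lambda\le t$, and let $S$ be a set of at most $t$ vertices. Then $G$ contains a path of length $\lambda$ from $u$ to $u'$ whose interior avoids $S$.
\end{claim}

\begin{proof}
Let $m=2$ if $4$ divides $\lambda$, and $m=3$ otherwise. We can write $\lambda=\sum_{g=1}^m(4b_g-2)$ with $a\le b_g\le t$.

We choose distinct neighbors $u=u_0,u_1,\dots,u_m=u'$ of $x$, with $u_1,\dots,u_{m-1}\notin S$, such that every cherry $u_{g-1}xu_g$ is flexible. If $m=3$, first choose $u_1$ to be good for $x$ with $u_0xu_1$ flexible. In either case, $u_{m-2}$ and $u_m$ are now good for $x$, and we choose $u_{m-1}$ to form flexible cherries with both. Each choice excludes at most $d(x)/2+t+3<d(x)$ neighbors, so it can be made.

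For $g=1,\dots,m$ in turn, use Lemma~\ref{lem:detour} to join $u_{g-1}$ to $u_g$ by a path of length $4b_g-2$. We require its interior to avoid $S$, the vertices $u_0,\dots,u_m$ and the earlier paths. These are at most $t+\lambda+1\le s$ vertices. The union of the $m$ paths is the required path.
\end{proof}

Let $G_1$ consist of the edges of $G$ whose ends are both tame and are each good for the other. Then
\[
e(G)-e(G_1)\le\sum_{x:\,d(x)>0}\frac{32r(x)}{d(x)}\le\frac{32Kn^{1+1/a}2^n}{D}=D2^n ,
\]
so $G_1$ has average degree at least $2D$. By \eqref{eq:cherries}, the number of cherries of $G_1$ that are flexible in $G_1$ is at least
\[
2^n\Big(\binom{2D}2-\frac{D^2}{32}\Big)\ge D^22^n .
\]
There are $n2^n$ ordered pairs of adjacent vertices in $Q_n$, and $D^2/n\ge t$. Hence there are an edge $zy$ of $G_1$ and a set $Y$ of $t$ vertices such that $y'zy$ is a flexible cherry of $G_1$ for every $y'\in Y$.

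The vertex $y$ has more than $s$ neighbors in $G_1$. Otherwise, Lemma~\ref{lem:detour} with $S=N_{G_1}(y)$ would give a path in $G_1$ of length $4a-2$ ending at $y$ whose interior contains no neighbor of $y$. Let $U$ be a set of $t$ neighbors of $y$ in $G_1$. The sets $U$ and $Y$ lie in different parts of the bipartite graph $Q_n$, so they are disjoint.

Fix a bipartition of $F$. Map the branch vertices in one part injectively into $U$, and those in the other part injectively into $Y$. We embed the paths of $F$ one at a time. At each moment, let $S$ be the set of vertices used so far, including the images of all branch vertices, so that $|S|\le t$. Let the next path have length $\lambda\ge16a$.

If both of its ends lie in $U$, then $\lambda$ is even, and we apply Claim~\ref{cl:join} with $x=y$. If both lie in $Y$, we apply it with $x=z$. Otherwise, the ends are some $y'\in Y$ and $u\in U$, and $\lambda$ is odd. By Lemma~\ref{lem:detour}, $G_1$ contains a path of length $4a-2$ from $y'$ to $y$ whose interior avoids $S$. Deleting $y$ leaves a path of length $4a-3$ from $y'$ to a vertex $u'\in N_{G_1}(y)\setminus S$. Add this path to $S$. The vertices $u'$ and $u$ are distinct and good for $y$, and $\lambda-(4a-3)$ is even and at least $12a+3$. So Claim~\ref{cl:join} with $x=y$ completes the path. In this way we embed all of $F$.
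\end{proof}

\subsection{Proof of Proposition~\ref{prop:mobius}}

\begin{proof}[Proof of Proposition~\ref{prop:mobius}]
Let $H$ be the hypergraph. For a vertex $u$, let $L_u$ be the graph of the pairs that form an edge of $H$ with $u$. Put $K=K(a,6a)$ and $C=2K$. By Lemma~\ref{lem:few}, each $L_u$ has at most $Kn^{1+1/a}$ edges that are not $(a,6a,1)$-flexible. Since $e(H)>Kn^{2+1/a}$, there is an edge $uvw$ of $H$ such that $vw$, $wu$ and $uv$ are $(a,6a,1)$-flexible in $L_u$, $L_v$ and $L_w$, respectively.

We can therefore choose, one after another, paths $P_u\subseteq L_u$ from $v$ to $w$, $P_v\subseteq L_v$ from $w$ to $u$, and $P_w\subseteq L_w$ from $u$ to $v$, each of length $2a-1$, with pairwise disjoint interiors. The interiors avoid $u,v,w$, so the three paths form a cycle $\Lambda$ on $6a-3$ vertices. Let $M$ be the complex formed by the $6a-3$ triples $\{x\}\cup f$ with $x\in\{u,v,w\}$ and $f\in E(P_x)$. All of them are edges of $H$.

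Each edge of $\Lambda$ lies in one triangle of $M$, and every other edge of $M$ lies in two. The link in $M$ of an interior vertex of $P_x$ is a path of length two. The link of $x\in\{u,v,w\}$ is $P_x$ extended by one new edge at each end, which is again a path. So $M$ is a connected surface whose boundary is the single cycle $\Lambda$. It has $6a-3$ vertices, $2(6a-3)$ edges and $6a-3$ triangles, so its Euler characteristic is $0$. By the classification of surfaces, $M$ is a M\"obius strip.
\end{proof}

\section{Conclusion}

\begin{itemize}
\item We have determined the limit of $\gamma(\ell)$ and the order of $\gamma(\ell)-\frac12$, but the only new exact value we obtain is $\gamma(4)=\frac34$. The next two cases are $\frac6{11}\le\gamma(6)\le\frac23$ and $\frac7{13}\le\gamma(7)\le\frac34$. It would also be of interest to find the asymptotic constant in Theorem~\ref{thm:C8}.

\item Each cycle found in the proof of Theorem~\ref{thm:main} has the chord $yv$. Let $C_{14}^+$ be a $14$-cycle with a chord joining two opposite vertices. The case $k=3$ of that proof bounds $\ex(Q_n,C_{14}^+)$ from above, and $C_{14}^+$ contains $C_8$. Together with Theorem~\ref{thm:C8}, this gives
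\[
\ex(Q_n,C_{14}^+)=\Theta(n^{3/4}2^n).
\]
So any improvement of the bound on $\gamma(7)$ has to find $14$-cycles without this chord.

\item The chord is also responsible for the extra factor $d/n$ in Theorem~\ref{thm:main}, compared with a random subgraph. In analogy with the Sidorenko gap studied in~\cite{DHNS}, one can ask the following.
\begin{question}
For $k\ge3$, what is the infimum of the numbers $\sigma$ such that, for every fixed $0<p<1$ and all large $n$, every subgraph of $Q_n$ with $p\,e(Q_n)$ edges contains at least $c_k\,p^{4k+2+\sigma}n^{2k+1}2^n$ copies of $C_{4k+2}$, for some $c_k>0$ independent of $p$?
\end{question}
Theorem~\ref{thm:main} shows that it is at most $1$.
\end{itemize}

\end{document}
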